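\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\sm}{\setminus}
\newcommand{\pol}[1]{{\sf P}[#1]}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\begin{center}
{\LARGE A Polynomial-Time Stable Set Algorithm\\[2mm] for Graphs with no Even Holes}
\\[\baselineskip] Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a maximum weight stable set in a graph with no even hole can be found
in polynomial time. The main tool is a list of polynomially many node sets with the
following property: for every stable set, any two nonadjacent nodes are separated by
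a listed set that contains only a bounded number of nodes of that stable set.

The same tool gives extended formulations of size $n^{O(\log n)}$ for the stable
set polytopes of these graphs.
\end{abstract}

\section{Introduction}\label{intro}
A {\em hole} is an induced cycle on at least four nodes. The {\em stable set
problem} asks for a stable set of maximum weight in a graph with rational node
weights. For perfect graphs, where every hole is even, it was solved in polynomial
time by Gr\"otschel, Lov\'asz, and Schrijver \cite{GLS}. Conforti, Gerards, and
Pashkovich \cite{CGP} took up the case that every hole is odd. They gave a
polynomial-time algorithm under the extra assumption that the graph is
{\em cap-free}: no node outside a hole has as its neighbors on that hole exactly the
two ends of an edge. Cameron, da Silva, Huang, and Vu\v{s}kovi\'c \cite{CSHV} found a
faster algorithm for that class.

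Polynomial-time algorithms are also known for graphs with no even hole and no
``pyramid'' (Chudnovsky, Thomass\'e, Trotignon, and Vu\v{s}kovi\'c \cite{CTTV}) and
for those with bounded clique number (Chudnovsky, Gartland, Hajebi, Lokshtanov, and
Spirkl \cite{XV}). Without extra assumptions, Husi\'c, Thomass\'e, and Trotignon
\cite{HTT} showed that the unweighted problem is fixed-parameter tractable. The
authors of \cite{XV} obtained a quasi-polynomial algorithm in \cite{IV}, from tree
decompositions whose bags have stability number $O(\log^{10}n)$. As they point out,
that algorithm would stay quasi-polynomial even with the bound $O(\log n)$, which
would be best possible by a construction of Sintiari and Trotignon \cite{ST}. They
left the existence of a polynomial-time algorithm open. We settle that question.

\begin{theorem}\label{algtheorem}
There is a polynomial-time algorithm that finds a maximum weight stable set in any
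graph with no even hole.
\end{theorem}

\noindent
The degree of the polynomial is very large, and we make no attempt to reduce it.

Write $\pol{G}$ for the {\em stable set polytope} of $G$, whose vertices are the
incidence vectors of the stable sets. An {\em extended formulation} for $\pol{G}$ is
a linear system, possibly with additional variables, whose solution set projects onto
$\pol{G}$. Formulations of polynomial size are given in \cite{CGP} for cap-free graphs
with no even hole. When caps are allowed, the tree decompositions of \cite{IV} lead
to size $n^{O(\log^{10}n)}$. We improve on this, but we do not reach polynomial size.

\begin{theorem}\label{poltheorem}
If $G$ has $n$ nodes and no even hole, then $\pol{G}$ has an extended formulation of
size $n^{O(\log n)}$.
\end{theorem}

We prove both theorems for a somewhat larger class. A {\em theta} consists of two
nonadjacent nodes and three internally disjoint paths between them, with no further
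edges. A {\em prism} consists of two disjoint triangles and three disjoint paths from
one to the other, with no further edges. An {\em even wheel} is a hole together with a
node that has an even number, at least four, of neighbors on it. Let $\cC$ be the
class of graphs that have no 4-hole, theta, prism, or even wheel as an induced
subgraph; these are the odd-signable graphs with no 4-hole. Each of the four excluded
configurations contains an even hole, so all graphs with no even hole are in $\cC$.

The only deep result that we use is the following. Given nonnegative weights $\mu$ on
the node set $V$ of $G$, call $X\subseteq V$ {\em $\mu$-balanced} if
$\mu(C)\le\mu(V)/2$ for every component $C$ of $G-X$.

\begin{theorem}[{\cite[Theorem 1.4]{XV}}]\label{domsep}
There is a positive integer $d$ such that for every $G\in\cC$ and all nonnegative
node weights $\mu$, some set of at most $d$ nodes forms, together with its neighbors,
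a $\mu$-balanced set.
\end{theorem}

\noindent
The letter $d$ denotes this constant throughout.

Our algorithm works with separators that may contain large stable sets, but that
contain few nodes of the {\em optimal} stable set. This point of view comes from the
work of Lokshtanov, Vatshelle, and Villanger \cite{LVV} and from the container method
of Abrishami, Chudnovsky, Pilipczuk, Rz\c{a}\.zewski, and Seymour \cite{ACPRS}. We
need two new results to apply it. Theorem~\ref{twonodes} gives polynomially many such
separators for pairs of nonadjacent nodes. With Theorem~\ref{domsep} and an idea of
Hajebi and Spirkl (see \cite{CCELM,HS}), this is enough to halve the graph repeatedly,
and that proves Theorem~\ref{poltheorem}. To get down to polynomial time we must be
able to discard old separators as fast as we introduce new ones. That is the purpose
of Theorem~\ref{step}.

\head{Notation.}
Graphs are finite and simple, and $G$ has node set $V$, with $n=|V|$. We identify a
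set of nodes with the subgraph it induces. Connected sets are nonempty; cliques may
be empty. Nodes that are called nonadjacent are distinct. For $X\subseteq V$, the
set $N(X)$ consists of the nodes outside $X$ with a neighbor in $X$, and
$N[X]=X\cup N(X)$. For $H\subseteq V$ we put $N_H(X)=N(X)\cap H$. Two sets are
{\em anticomplete} if they are disjoint and no edge joins them. They are
{\em fully adjacent} if they are disjoint and all edges between them are present. The
largest sizes of a stable set and of a clique in $X$ are $\alpha(X)$ and $\omega(X)$.

\section{Solving the stable set problem by recombination}\label{algorithm}
Let $G\in\cC$ have weights $w$. After deleting nodes and scaling, we may assume that
the weights are positive integers. Number the nodes $v_1,\ldots,v_n$ and replace
$w(v_i)$ by $2^nw(v_i)+2^{i-1}$. Now different sets have different weights, and the
unique heaviest stable set $I^*$ is also optimal for the old weights.

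Let $\cF$ be a family of subsets of $V$ with $\emptyset\in\cF$; we specify it in
Section~\ref{pfthm1}. In round $k$ the algorithm computes, for each $F\in\cF$, a stable
set $S^k_F$ of $G-F$.

\begin{quote}
In round $0$, let $S^0_F$ be the set of isolated nodes of $G-F$.

In round $k=1,\ldots,n$, choose for each component $C$ of $G-F$ the heaviest of the
sets $S^{k-1}_{F'}\cap C$ with $F'\in\cF$, and let $S^k_F$ be the union of the chosen sets.

Return $S^n_\emptyset$.\hfill({\em Recombination})
\end{quote}

\noindent
This takes time polynomial in $|\cF|$ and the size of the input.

Call a set {\em free} if it is disjoint from $I^*$. A {\em piece} is a pair $(F,C)$
where $F\in\cF$ is free and $C$ is a component of $G-F$. The piece is
{\em correct in round $k$} if $S^k_F\cap C=I^*\cap C$.

\begin{fact}\label{recombine}
Let $(F,C)$ be a piece.
\begin{enumerate}[(a)]
\itemsep 0mm
\item If $F'\in\cF$ is free and all pieces $(F',C')$ with $C'\cap C\ne\emptyset$ are
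correct in round $k-1$, then $(F,C)$ is correct in round $k$.
\item If $|C|=1$, then $(F,C)$ is correct in every round.
\end{enumerate}
\end{fact}
\begin{proof}
No node of $I^*\sm C$ has a neighbor in $C$. So $I^*\cap C$ is the heaviest stable
subset of $C$. In (a), both $S^{k-1}_{F'}$ and $I^*$ avoid $F'$, so
$S^{k-1}_{F'}\cap C=I^*\cap C$, and this set is chosen for $C$ in round $k$. In (b) we
have $I^*\cap C=C$, as weights are positive. So $(F,C)$ is correct in round $0$, and it
stays correct by (a) with $F'=F$.
\end{proof}

\head{Outline.}
Section~\ref{cliques} collects facts on covering by cliques. In Section~\ref{barriers}
we construct the sets, called barriers, from which $\cF$ is built.
Section~\ref{frames} gives a recursive decomposition of $G$. The algorithm never
computes that decomposition. We only use it, in Section~\ref{pfthm1}, to show that
correctness spreads from single nodes to the whole graph.

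\subsection{Covering by cliques}\label{cliques}
We start with three known properties of graphs with no 4-hole.

\begin{fact}\label{c4}
Let $G$ have no 4-hole.
\begin{enumerate}[(a)]
\itemsep 0mm
\item If $u$ and $v$ are nonadjacent, then $N[u]\cap N[v]$ is a clique.
\item $G$ has $O(n^2)$ maximal cliques {\em (Farber \cite{F})}, and they can be listed
in polynomial time {\em \cite{TIAS}}.
\item Each $X\subseteq V$ is a union of at most $\alpha(X)^2$ cliques
{\em (Wagon \cite{W})}.
\end{enumerate}
\end{fact}
\noindent
Part (a) is immediate. For (c), take a maximum stable set $J$ in $X$. The nodes of $X$
with two or more neighbors in $J$ lie in $\binom{|J|}{2}$ cliques, by (a). Each
$v\in J$ forms a clique with the nodes of $X$ whose only neighbor in $J$ is $v$.

\begin{lemma}\label{popular}
Let $G$ have no 4-hole and let $p$ be a positive integer. Let $\mu\in\R^V_+$ satisfy
$\mu(V)\le1$ and $\mu(K)\le 1/p^2$ for every clique $K$. Then
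$\{v\in V:\mu(N[v])\ge 2/p\}$ is a union of at most $p^2$ cliques.
\end{lemma}
\begin{proof}
If this set contained $p$ pairwise nonadjacent nodes, then Fact~\ref{c4}(a) would give
$\mu(V)\ge 2-\binom p2/p^2>1$. Now apply Fact~\ref{c4}(c).
\end{proof}

\noindent
The next lemma is a special case of a result of Hajebi and Spirkl; see \cite{HS} and
the account in \cite{CCELM}. We include a short proof of the case that we need.

\begin{lemma}[Hajebi and Spirkl]\label{hitting}
For all positive integers $r,k$ there is an integer $c(r,k)$ with the following
property. Let $G$ have no 4-hole and let $\cA$ be a family of nonempty sets of at most
$r$ nodes. Then $\cA$ has $k$ pairwise anticomplete members, or some union of at most
$c(r,k)$ cliques meets every member of $\cA$.
\end{lemma}
\begin{proof}
Assume $\cA\neq\emptyset$. Put $p=3r^2k^2$ and $\varepsilon=p^{-3}$. By the minimax
theorem, one of the following two cases occurs.

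In the first case, there is a random clique that meets each member of $\cA$ with
probability at least $\varepsilon$. Let $U$ consist of the nodes that lie in this clique
with probability at least $\varepsilon/r$. Then $U$ meets every member of $\cA$, and
$\alpha(U)\le r/\varepsilon$. So $U$ is a union of at most $r^2p^6$ cliques.

In the second case, there is a random member $A$ of $\cA$ that meets each clique with
probability at most $\varepsilon$. Then Lemma~\ref{popular} applies to
$\mu(v)=\Pr(v\in A)/r$; let $U$ be the set in that lemma. The probability that $A$
meets $U$ is at most $p^2\varepsilon=1/p$. Given an outcome $A$ that avoids $U$, an
independent copy of $A$ meets $N[A]$ with probability at most
$r\mu(N[A])\le 2r^2/p$. So two independent copies fail to be anticomplete with
probability at most $3r^2/p=1/k^2$. Hence, with positive probability, $k$ independent
copies are pairwise anticomplete.
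\end{proof}

\noindent
Put $c_1=c(d,2)$. At the cost of a few cliques, we can have two anticomplete choices
for the set in Theorem~\ref{domsep}. This way of combining that theorem with
Lemma~\ref{hitting} underlies the ``loose separability'' of Hajebi and Spirkl, as
described in \cite{CCELM}.

\begin{lemma}\label{twochoices}
Let $G\in\cC$ and $\mu\in\R^V_+$. Then there are a union $Q$ of at most $2c_1$ cliques
and anticomplete, possibly empty, sets $Z_1,Z_2$ of at most $d$ nodes each, such that
both $Q\cup N[Z_1]$ and $Q\cup N[Z_2]$ are $\mu$-balanced.
\end{lemma}
\begin{proof}
Let $\cA$ consist of the sets $Z$ with $|Z|\le d$ such that $Q_Z\cup N[Z]$ is
$\mu$-balanced for some union $Q_Z$ of at most $c_1$ cliques. If $\emptyset\in\cA$,
take $Z_1=Z_2=\emptyset$. Assume $\emptyset\notin\cA$. For any union $Q'$ of at most
$c_1$ cliques, Theorem~\ref{domsep} applied to $G-Q'$ gives a member of $\cA$ that is
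disjoint from $Q'$. So, by Lemma~\ref{hitting}, $\cA$ has anticomplete members
$Z_1,Z_2$. Take $Q=Q_{Z_1}\cup Q_{Z_2}$.
\end{proof}

\subsection{Separating two nonadjacent nodes}\label{barriers}
Let $y$ and $b$ be nonadjacent and let $I$ be a stable set. The set $N(y)$ separates
$y$ from $b$, but it may contain many nodes of $I$. We can replace these nodes by their
neighbors, but then the separator depends on too much of $I$ to be guessed. We show
that it suffices to do this for a bounded number of them, if we also delete a bounded
number of cliques.

We first consider three neighbors of $y$. Deriving clique separators from such triples
and then combining them is a strategy of \cite{IV}, where it is used to separate $y$
from $b$ by $O(\log^8n)$ cliques. The outcome of the next lemma is a simple form of the
structure in the three-in-a-tree theorem of Chudnovsky and Seymour \cite{CS}.

\begin{lemma}\label{threelegs}
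Let $G\in\cC$, let $y\in V$, and let $D\subseteq V\sm N[y]$ be connected. Let
$x_1,x_2,x_3$ be pairwise nonadjacent neighbors of $y$, each with exactly one neighbor
in $D$, and put $H=D\cup\{x_1,x_2,x_3\}$. Then there are connected sets
$C_i\subseteq H$ with $x_i\in C_i$ such that, with $A_i=N_H(C_i)$, the three sets
$C_i\cup A_i$ are pairwise disjoint and $A_1,A_2,A_3$ are pairwise fully adjacent.
\end{lemma}
\begin{proof}
The nodes $x_1,x_2,x_3$ have degree one in $H$. So a minimal induced tree in $H$ that
contains all three would form a theta with $y$. Hence:
\begin{equation}\label{notree}
\text{no induced tree in $H$ contains $x_1,x_2,x_3$.}
\end{equation}
Let $\{i,j,k\}=\{1,2,3\}$ and let $P$ be an induced $x_jx_k$-path in $H$. By
(\ref{notree}), $x_i\notin N[P]$. Let $C$ be the component of $H\sm N[P]$ that contains
$x_i$. The set $N_H(C)$ is nonempty and lies in $N(P)$. We claim:
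\begin{equation}\label{sameedge}
\text{$P$ has an edge whose ends are the neighbors on $P$ of every $u\in N_H(C)$.}
\end{equation}
Let $u\in N_H(C)$ and take an induced $x_iu$-path in $C\cup\{u\}$. If $u$ has only one
neighbor on $P$, then this path and $P$ violate (\ref{notree}). If the first and the
last neighbor of $u$ on $P$ are nonadjacent, we get the same violation after deleting
the nodes of $P$ between them. So $N_P(u)$ consists of the two ends of an edge.

Suppose that $N_P(u)\ne N_P(v)$ for some $u,v\in N_H(C)$. Take an induced $uv$-path $L$
with interior in $C$. All nodes of $L$ have degree at least two in $H$, so
$L\subseteq D$. If $N_P(u)$ and $N_P(v)$ are disjoint, then $L$ forms a prism with the
hole $P\cup\{y\}$. If they share a node $z$, then $(P\sm\{z\})\cup\{y\}\cup L$ is a hole
on which $z$ has exactly four neighbors. Both are impossible, so (\ref{sameedge}) holds.

Apply (\ref{sameedge}) to any induced $x_2x_3$-path. This gives a triangle $b_1b_2b_3$
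and disjoint induced $x_ib_i$-paths $L_i$ in $H$, such that the only edges between
these paths are those of the triangle. For $\{i,j,k\}=\{1,2,3\}$, let $C_i$ be the
component of $H\sm N[L_j\cup L_k]$ that contains $x_i$, and let $A_i=N_H(C_i)$. Since
$b_i\neq x_i$ and $L_i\sm\{b_i\}\subseteq C_i$, we have $b_i\in A_i$. So, by
(\ref{sameedge}), the neighbors on $L_j\cup L_k$ of each node of $A_i$ are exactly $b_j$
and $b_k$.

The node $b_k$ is adjacent to all of $A_j$ and to none of $C_i$. So $C_i$ avoids $A_j$.
As $C_i$ is connected and $x_i\notin C_j$, it also avoids $C_j$. In particular, $C_i$
and $C_j$ are anticomplete.

Now let $u\in A_i$ and $v\in A_j$. Consider the union of $L_k$, an induced $x_iu$-path
in $C_i\cup\{u\}$, and an induced $x_jv$-path in $C_j\cup\{v\}$. If $u=v$, this union is
an induced tree, contrary to (\ref{notree}). So $A_i\cap A_j=\emptyset$, and the sets
$C_i\cup A_i$ are pairwise disjoint. It follows that $u$ has no neighbor in $C_j$ and
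$v$ has none in $C_i$. So the union is also an induced tree if $u$ and $v$ are
nonadjacent. Hence $A_i$ and $A_j$ are fully adjacent.
\end{proof}

\noindent
Put $c_2=c(3,9)$.

\begin{theorem}\label{twonodes}
Let $y,b$ be nonadjacent nodes of $G\in\cC$ and let $X\subseteq N(y)\sm N(b)$ be stable.
Then there are a set $X'\subseteq X$ with $|X'|\le c_2$ and a union $Q$ of at most $c_2$
maximal cliques, such that no node of $X$ has a neighbor in the component of
\begin{equation}\label{deleted}
G-\bigl(N[X'\cup\{y\}]\cup(Q\sm\{b\})\bigr)
\end{equation}
that contains $b$.
\end{theorem}
\begin{proof}
Let $B$ be the component of $G-N[X\cup\{y\}]$ that contains $b$. We will choose $X'$ and
$Q$ so that the component in the theorem lies in $B$. Put $T=N(B)\sm N[y]$. Each
$t\in T$ has a neighbor $x(t)$ in $X$, which is unique by Fact~\ref{c4}(a). We say that
a clique $K$ {\em cuts off} $t\in T$ if $b\notin K$ and $K$ meets every $bt$-path in
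$B\cup\{t\}$. Here $t\in K$ is allowed.

\head{Pockets.}
A {\em pocket} is a connected set $E\subseteq B\sm N[b]$ such that $N_B(E)$ is a clique.
If two different pockets $E,E'$ are not anticomplete, then $E\cup E'$ is a pocket.
Indeed, the union is connected, so by symmetry we may assume that $N_B(E')$ meets $E$.
Then the clique $N_B(E')$ lies in $E\cup N_B(E)$, so $N_B(E\cup E')\subseteq N_B(E)$.

Thus the maximal pockets are pairwise anticomplete. Let $B_0$ be the set of nodes of $B$
that are in no pocket. Then $b\in B_0$, the components of $B\sm B_0$ are the maximal
pockets, and $N_B(E)\subseteq B_0\sm\{b\}$ for each maximal pocket $E$.

For $t\in T$, let $\Gamma(t)$ be the union of $N(t)\cap B_0$ and the sets $N_B(E)$, over
all maximal pockets $E$ in which $t$ has a neighbor. Call $t$ {\em hidden} if
$\Gamma(t)$ is a clique that does not contain $b$. Let $\cA$ consist of the sets
$$\{x(t),t,s\}\ \text{ with $t$ hidden and $s\in\Gamma(t)$,}\qquad
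\{x(t),t\}\ \text{ with $t\in T$ not hidden.}$$
Each member of $\cA$ contains exactly one node of $T$.

\head{Claim 1.}
{\em If $t,t'\in T$ lie in anticomplete members $A,A'$ of $\cA$ with $|A|=|A'|$, then no
clique cuts off both $t$ and $t'$.}

\smallskip\noindent
Suppose that $K$ does. It meets at most one maximal pocket. If it meets the maximal
pocket $E$, put $K^*=N_B(E)$; otherwise put $K^*=K\cap B$. In both cases $K^*$ is a
clique with $K\cap B_0\subseteq K^*\subseteq B_0\sm\{b\}$. For $u\in\{t,t'\}$ we have:
\begin{equation}\label{shadow}
K^*\subseteq\Gamma(u)\ \text{ if $u\in K$,}\qquad
\Gamma(u)\subseteq K^*\ \text{ if $u\notin K$.}
\end{equation}
The first inclusion follows from the definition of $\Gamma(u)$. For the second, suppose
that $u\notin K$ and $v\in\Gamma(u)\sm K^*$. Then $v\notin K$. Every component of
$B\sm K$ that does not contain $b$ is a pocket, so $B\sm K$ contains a $bv$-path.
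Moreover, $v$ is adjacent to $u$, or both have neighbors in a maximal pocket $E'$. Such
an $E'$ avoids $K$, because $v\in N_B(E')\sm K^*$. So $K$ does not cut off $u$, a
contradiction. This proves (\ref{shadow}).

As $t$ and $t'$ are nonadjacent, we may assume that $t\notin K$. By (\ref{shadow}), $t$
is hidden and $A=\{x(t),t,s\}$ with $s\in K^*$. Since $|A'|=|A|$, also $t'$ is hidden,
and $A'=\{x(t'),t',s'\}$ with $s'\in\Gamma(t')$. By (\ref{shadow}), one of the cliques
$K^*$ and $\Gamma(t')$ contains the other. So $s$ and $s'$ are equal or adjacent. This
contradiction proves Claim~1.

\head{Claim 2.}
{\em $\cA$ does not have nine pairwise anticomplete members.}

\smallskip\noindent
Otherwise five of them have the same size. Let $t_1,\ldots,t_5$ be their nodes in $T$,
and put $x_i=x(t_i)$ and $H_i=B\cup\{t_i,x_i\}$. Let $W_i$ be the component of
$H_i\sm N[b]$ that contains $x_i$. Call $i$ {\em narrow} if $N_{H_i}(W_i)$ is a clique.
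We may assume that either all or none of $1,2,3$ are narrow.

Apply Lemma~\ref{threelegs} with $D=B\cup\{t_1,t_2,t_3\}$. The resulting sets
$C_i\cup A_i$ are disjoint and contain $x_i$ and $t_i$, so $C_i\cup A_i\subseteq H_i$.
As $G$ has no 4-hole, at least two of $A_1,A_2,A_3$ are cliques, say $A_1$ and $A_2$.

If $b$ is in neither $C_1\cup A_1$ nor $C_2\cup A_2$, then the clique $A_1\cup A_2$ cuts
off $t_1$ and $t_2$. So, by Claim~1 and symmetry, we may assume $b\in C_1\cup A_1$. If
$b\in C_1$, then $A_1$ cuts off $t_2$ and $t_3$. Hence $b\in A_1$.

Then, for $i=2,3$, the node $b$ is adjacent to all of $A_i$ and to none of $C_i$. So
$W_i=C_i$ and $N_{H_i}(W_i)=A_i$. As $A_2$ is a clique, $2$ is narrow. Therefore $3$ is
narrow, and $A_2\cup A_3$ is a clique. It cuts off $t_2$ and $t_3$, contrary to Claim~1.
This proves Claim~2.

\medskip\noindent
By Lemma~\ref{hitting}, some union $Q$ of at most $c_2$ cliques meets every member of
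$\cA$. We may take these cliques maximal. Put $X'=X\cap Q$; then $|X'|\le c_2$. Let $B'$
be the component of (\ref{deleted}) that contains $b$.

Suppose $B'\not\subseteq B$. Then $B'$ contains a path from $b$ to a node $t\in N(B)$,
with all other nodes in $B$. As $t\in B'$, we have $t\in T$, $t\notin Q$, and
$x(t)\notin Q$. Since $Q$ meets every member of $\cA$, it follows that $t$ is hidden and
$\Gamma(t)\subseteq Q\sm\{b\}$. So $\Gamma(t)$ avoids $B'$. However, the last node of the
path that lies in $B_0$ belongs to $\Gamma(t)$. Hence $B'\subseteq B$, and no node of $X$
has a neighbor in $B'$.
\end{proof}

\noindent
We use Theorem~\ref{twonodes} in the following form. A component is {\em nontrivial} if
it has more than one node.

\begin{corollary}\label{barrier}
Given $G\in\cC$, we can list in polynomial time a family of node sets, called
{\em barriers}, such that the following hold for every stable set $I$.
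\begin{enumerate}[(a)]
\itemsep 0mm
\item For each clique $K$ there is a barrier $F$ disjoint from $I$, such that every
nontrivial component of $G-F$ avoids $K$.
\item For all nonadjacent $y,b$ there is a barrier $F$ disjoint from $I$, such that
every nontrivial component of $G-F$ avoids $N[y]$ or avoids $N[b]$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\cS$ consist of the maximal cliques and the sets $N(B')$, where $B'$ is the
component of (\ref{deleted}) that contains $b$. Here $y$ runs over all nodes, $X'$ over
all sets of at most $c_2$ nodes, $b$ over $V\sm N[X'\cup\{y\}]$, and $Q$ over all unions
of at most $c_2$ maximal cliques. The barriers are the sets
$$(\Sigma\sm J)\cup N(J)\qquad
\text{with $\Sigma\in\cS$, $J\subseteq\Sigma$, and $|J|\le c_2+1$.}$$
By Fact~\ref{c4}(b), they can be listed in polynomial time.

Suppose that $\Sigma\in\cS$ and that $J=\Sigma\cap I$ has at most $c_2+1$ nodes. Then the
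corresponding barrier $F$ is disjoint from $I$, and the nodes of $J$ are isolated in
$G-F$. So every nontrivial component of $G-F$ avoids $\Sigma$. Taking for $\Sigma$ a
maximal clique containing $K$ proves (a).

For (b), apply Theorem~\ref{twonodes} to $X=(I\cap N(y))\sm N(b)$. Let $B'$ be the
resulting component and put $\Sigma=N(B')$. Then $\Sigma$ lies in
$N(y)\cup N(X')\cup Q$ and avoids $X$, while $I$ avoids $N(X')$. So $\Sigma\cap I$ lies
in $Q\cup(N(y)\cap N(b))$, which is a union of at most $c_2+1$ cliques. Hence
$|\Sigma\cap I|\le c_2+1$. Finally, consider a connected set that avoids $\Sigma$.
Either it lies in $B'$ and so avoids $N[y]$, or it avoids $N[B']$ and so avoids $N[b]$.
\end{proof}

\subsection{Keeping boundaries simple---frames}\label{frames}
If we keep splitting a graph by Lemma~\ref{twochoices}, more and more neighborhoods
contribute to the boundaries of the parts. The usual remedy, due to Robertson and
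Seymour \cite{RS}, is to balance the boundary instead of the part. Here we put weight
on the nodes $y$ whose neighborhoods form the boundary, because $N(y)$ is no longer
needed for a component that is anticomplete to $N[y]$. This fails when these nodes form
a clique, as a clique cannot be split. The next lemma lets us prevent large cliques
from arising among them.

\begin{lemma}\label{nested}
There is a function $h(q)=O(q\log q)$ with the following property. Let $q\ge2$ be an
integer, let $R$ be a connected set in $G\in\cC$, and let $Y$ be anticomplete to $R$,
with $|Y|\le q^2$ and $\omega(Y)<2q$. Put
$$U=\{v\in N(R):\omega(N(v)\cap Y)\ge q\}.$$
Then $U\subseteq N(Y_0)$ for some $Y_0\subseteq Y$ with $|Y_0|\le h(q)$.
\end{lemma}
\begin{proof}
Let $K$ be a maximal clique of $Y$. We claim that the sets $N_K(v)$ with $v\in N(R)$ and
$|N_K(v)|\ge q$ form a chain. Suppose that two of them, $N_K(v)$ and $N_K(v')$, are
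incomparable. Take $y\in N_K(v)\sm N_K(v')$ and $y'\in N_K(v')\sm N_K(v)$. As $|K|<2q$,
there is also a node $z\in N_K(v)\cap N_K(v')$. Since $G$ has no 4-hole, $v$ and $v'$ are
nonadjacent. An induced $vv'$-path with interior in $R$ forms a hole with $y$ and $y'$.
The neighbors of $z$ on this hole are exactly $v,y,y',v'$. This is an even wheel, so the
claim holds.

Select the smallest member of each nonempty chain. Every node of $U$ is fully adjacent
to a selected set, so it suffices that $Y_0$ meets all selected sets. There are $O(q^4)$
of them, by Fact~\ref{c4}(b), and each has at least $q\ge|Y|/q$ nodes. So we can
repeatedly choose a node of $Y$ that lies in at least a fraction $1/q$ of the selected
sets not yet met. After $O(q\log q)$ choices all are met.
\end{proof}

\noindent
Put $p=8d$ and $c_3=2c_1+p^2+1$. From now on, fix an integer $q>d$ so large that
\begin{equation}\label{constants}
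\frac{q+d}{q^2}\le\frac1{p^2}\qquad\text{and}\qquad
d+h(q)+c_3(q+d+1)\le\frac{q^2}{4}.
\end{equation}
A {\em frame} in $G$ is a pair $(R,Y)$ of anticomplete sets such that $R$ is connected,
$$\omega(Y)\le q+d,\qquad\text{and}\qquad |Y|+\alpha\bigl(N(R)\sm N(Y)\bigr)\le q^2.$$

\begin{theorem}\label{step}
Let $(R,Y)$ be a frame in $G\in\cC$. Then there are a union $Q$ of at most $c_3$ cliques
and anticomplete sets $Z_1,Z_2$ of at most $d$ nodes each, with the following property.
For $i=1,2$ and for every component $R'$ of $R\sm(Q\cup N[Z_i])$, we have $|R'|<|R|$, and
$(R',Y')$ is a frame for some $Y'\subseteq Y\cup Z_i$.
\end{theorem}
\begin{proof}
Put $W=N(R)\sm N(Y)$, let $J$ be a maximum stable set in $W$, and put $M=Y\cup J$. As $W$
is anticomplete to $Y$, we have $|M|\le q^2$ and $\omega(M)\le q+d$. Let $\mu$ be $1/q^2$
on $M$ and $0$ elsewhere. By (\ref{constants}) and Lemma~\ref{popular}, the set
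$$U'=\{v\in V:|N[v]\cap M|\ge q^2/(4d)\}$$
is a union of at most $p^2$ cliques. Let $U$ and $Y_0$ be as in Lemma~\ref{nested}. Since
$U\subseteq N(R)\cap N(Y)$, the set $U$ avoids both $R$ and $M$.

Apply Lemma~\ref{twochoices} to the graph
$$H=(Y\cup N[R])\sm(U\cup U')$$
and the restriction of $\mu$. This gives $Z_1,Z_2\subseteq H$ and a union of at most
$2c_1$ cliques. Let $Q$ consist of that union, the set $U'$, and one node of $R$. Then $Q$
is a union of at most $c_3$ cliques.

Fix $Z\in\{Z_1,Z_2\}$, put $\Sigma=Q\cup N[Z]$, and let $R'$ be a component of
$R\sm\Sigma$. As $Q$ meets $R$, we have $|R'|<|R|$. Both $R\sm\Sigma$ and $M\sm\Sigma$ lie
in $H\sm\Sigma$. Let $C$ be the component of $H\sm\Sigma$ that contains $R'$. Then
\begin{equation}\label{away}
\text{$M\sm(C\cup\Sigma)$ is anticomplete to $C$.}
\end{equation}
By balancedness, $|M\cap C|\le q^2/2$. As $Z$ avoids $U'$, we have
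$|M\cap N[Z]|\le q^2/4$. Also $|M\cap Q|\le c_3(q+d)$. Together:
\begin{equation}\label{count}
|M\cap(C\cup\Sigma)|\le\tfrac34q^2+c_3(q+d).
\end{equation}
Define
$$Y'=Z\cup Y_0\cup\bigl(Y\cap(C\cup\Sigma)\bigr).$$
This set lies in $Y\cup Z$, so it is anticomplete to $R'$.

First we bound $\omega(Y')$. A clique of $Y'$ that is not contained in $Y$ has a node
$z\in Z\sm Y$. Then $z\in N[R]\sm U$, so the clique has fewer than $q$ nodes in $Y$. It has
at most $d$ other nodes. Hence $\omega(Y')\le q+d$.

Next put $W'=N(R')\sm N(Y')$. We claim that
\begin{equation}\label{newboundary}
W'\subseteq Q\cup(W\cap C).
\end{equation}
Let $v\in W'\sm Q$. Then $v$ is in $N[R]$ but not in $N[Y']$, and $N[Y']$ contains
$N[Z]\cup U$. So $v\in H\sm\Sigma$. As $v$ has a neighbor in $R'$, it lies in $C$. It does
not lie in $R$, because $R'$ is a component of $R\sm\Sigma$. So $v\in N(R)$. By
(\ref{away}), a neighbor of $v$ in $Y$ would be in $C\cup\Sigma$, and thus in $Y'$. So $v$
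has no neighbor in $Y$, and $v\in W$. This proves (\ref{newboundary}).

By (\ref{away}), a stable set in $W\cap C$ remains a stable set in $W$ when we add
$J\sm(C\cup\Sigma)$ to it. As $J$ is maximum,
$\alpha(W\cap C)\le|J\cap(C\cup\Sigma)|$. Now (\ref{newboundary}), (\ref{count}), and
(\ref{constants}) give
$$|Y'|+\alpha(W')\le d+h(q)+c_3+|M\cap(C\cup\Sigma)|\le q^2.$$
So $(R',Y')$ is a frame.
\end{proof}

\subsection{Recombining along frames---Proof of Theorem \ref{algtheorem}}\label{pfthm1}
Let $\cF$ consist of all unions of at most $q^2+q^4+c_3+d^2$ barriers, including the empty
union. This bound is an absolute constant, so $\cF$ can be listed in polynomial time.

We say that a connected set is {\em shielded from} a node $y$ if, for some free barrier
$F$, it lies in a component of $G-F$ that avoids $N[y]$. The point of this definition is
that one barrier suffices for each node $y$, however that node arose.

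\begin{lemma}\label{induction}
Let $(R,Y)$ be a frame. Let $(F,C)$ be a piece such that $C\subseteq R$ and $C$ is shielded
from every node of $Y$. Then $(F,C)$ is correct in every round $k\ge|R|$.
\end{lemma}
\begin{proof}
We use induction on $|R|$. Take $Q,Z_1,Z_2$ from Theorem~\ref{step} and put
$W=N(R)\sm N(Y)$. By Fact~\ref{c4}(c), $W\cup Q$ is a union of at most $q^4+c_3$ cliques.
Let $F'$ be the union of the following free barriers:
\begin{enumerate}[(i)]
\itemsep 0mm
\item for each $y\in Y$, one that shields $C$ from $y$;
\item for each of the cliques that make up $W\cup Q$, one given by
Corollary~\ref{barrier}(a) for $I^*$;
\item for each pair $(z_1,z_2)\in Z_1\times Z_2$, one given by Corollary~\ref{barrier}(b)
for $I^*$.
\end{enumerate}
Then $F'$ is a free member of $\cF$. By Fact~\ref{recombine}, it suffices to show that
$(F',C')$ is correct in round $k-1$ for each nontrivial component $C'$ of $G-F'$ that meets
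$C$.

The set $C'$ is connected, meets $C$, and avoids the barriers in (i). So these barriers
also shield $C'$ from the nodes of $Y$. In particular, $C'$ avoids $N[Y]$. By (ii), it
avoids $W\cup Q$. Hence $C'$ avoids $N(R)$, and as it meets $R$, we get
$C'\subseteq R\sm Q$.

By (iii), for every $(z_1,z_2)\in Z_1\times Z_2$, the set $C'$ is shielded from $z_1$ or
from $z_2$. So there is an $i\in\{1,2\}$ such that $C'$ is shielded from all nodes of $Z_i$.
Then $C'$ lies in a component $R'$ of $R\sm(Q\cup N[Z_i])$. Theorem~\ref{step} gives a frame
$(R',Y')$ with $|R'|<|R|$ and $Y'\subseteq Y\cup Z_i$. As $C'$ is shielded from every node of
$Y'$, the induction hypothesis shows that $(F',C')$ is correct in round $k-1$.
\end{proof}

\noindent
The following result contains Theorem~\ref{algtheorem}.

\begin{theorem}
For graphs in $\cC$, recombination with the family $\cF$ finds a maximum weight stable set
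in polynomial time.
\end{theorem}
\begin{proof}
For each component $R$ of $G$, the pair $(R,\emptyset)$ is a frame and $(\emptyset,R)$ is a
piece. By Lemma~\ref{induction}, this piece is correct in round $n$. So
$S^n_\emptyset=I^*$. The running time is polynomial because $\cF$ is listed in polynomial
time.
\end{proof}

\section{Stable set polytopes}
By Theorem~\ref{algtheorem} and the equivalence of optimization and separation \cite{GLS},
we can separate over $\pol{G}$ in polynomial time when $G$ has no even hole. We do not know
how to turn recombination into a linear program of polynomial size. The obstacle is that it
cuts solutions down to smaller sets: in Lemma~\ref{induction}, the set $C'$ need not lie in
$C$. So we use barriers in a plain recursion instead.

\subsection{Balanced separators that avoid a stable set}
\begin{lemma}\label{halving}
Given $G\in\cC$ with $n\ge2$, we can list in polynomial time a family $\cF'$ of node sets
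such that each stable set of $G$ avoids a member of $\cF'$, and for each $F\in\cF'$ all
components of $G-F$ have at most $n/2$ nodes.
\end{lemma}
\begin{proof}
Let $\cF'$ consist of those unions $F$ of at most $2c_1+d^2$ barriers for which all
components of $G-F$ have at most $n/2$ nodes. Take $Q,Z_1,Z_2$ from Lemma~\ref{twochoices},
with all weights equal to $1$. Given a stable set $I$, let $F$ be the union of barriers
disjoint from $I$, given by Corollary~\ref{barrier} for the cliques that make up $Q$ and for
the pairs in $Z_1\times Z_2$. Each nontrivial component of $G-F$ avoids $Q\cup N[Z_1]$ or
avoids $Q\cup N[Z_2]$, so it has at most $n/2$ nodes. Hence $F\in\cF'$.
\end{proof}

\subsection{Proof of Theorem \ref{poltheorem}}
We use the following result of Balas \cite{B}. If nonempty polytopes $P_1,\ldots,P_k$ have
extended formulations $A^ix+B^iy\le e^i$, then the convex hull of their union has the
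extended formulation
\begin{equation}\label{balas}
x=\sum_i x^i,\qquad\sum_i\lambda_i=1,\qquad
A^ix^i+B^iy^i\le\lambda_ie^i,\quad\lambda_i\ge0\quad(i=1,\ldots,k).
\end{equation}

\begin{theorem}
For $G\in\cC$, an extended formulation for $\pol{G}$ of size $n^{O(\log n)}$ can be
constructed in time $n^{O(\log n)}$.
\end{theorem}
\begin{proof}
For a single node, use $0\le x\le1$. Let $n\ge2$. By Lemma~\ref{halving}, $\pol{G}$ is the
convex hull of its faces $\{x\in\pol{G}:x_v=0\ (v\in F)\}$ with $F\in\cF'$. Each such face
is the product of the stable set polytopes of the components of $G-F$. These are at most $n$
graphs in $\cC$, each with at most $n/2$ nodes. Construct their formulations recursively and
combine them by (\ref{balas}). All coefficients stay in $\{0,1,-1\}$. Size and time are thus
bounded by a function $f$ with $f(n)\le n^{O(1)}f(\lfloor n/2\rfloor)$, and so by
$n^{O(\log n)}$.
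\end{proof}

\end{document}
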